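\documentclass[11pt]{amsart}
\usepackage{amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\F}{\mathbb F}
\newcommand{\HH}{\mathbb H}
\newcommand{\LL}{\mathcal L}
\newcommand{\M}{\mathcal M}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\id}{id}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator*{\esssup}{ess\,sup}
\newcommand{\norm}[1]{\left\| #1 \right\|}
\newcommand{\Fn}[1]{\| #1 \|_{M(L^p)}}
\newcommand{\Fcb}[1]{\| #1 \|_{M_{cb}(L^p)}}
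\newcommand{\Scb}[1]{\| #1 \|_{M_{cb}(S_p)}}

\begin{document}

\title[Pull-backs and Fourier--Schur transference]
{Pull-back multipliers and the failure of Fourier--Schur transference}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{Primary 46L52; Secondary 43A22, 46L55}

\begin{abstract}
A function on a group defines a Fourier multiplier on the noncommutative
$L^p$-space of the group, and its pull-back to the pair groupoid defines a
Herz--Schur multiplier on the Schatten class $S_p$. For amenable groups the
two have the same completely bounded norm. We show that this fails in general,
for every $p\in(1,\infty)$ other than $2$. On a nonabelian free group the
function $s\mapsto i^{|s|}$ is a completely bounded Herz--Schur multiplier
for all $1<p<\infty$, but it is a bounded Fourier multiplier only for $p=2$.
We determine all radial Herz--Schur multipliers of free groups in this range,
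and give similar counterexamples on $\SL_2(\R)$ and $\SO_0(n,1)$. Pulling
these back to semidirect products, we show that de Leeuw's restriction theorem
fails for unimodular Lie groups, even for cocompact lattices. We also
characterize amenability by transference for semidirect product bundles.
\end{abstract}

\maketitle

\section{Introduction}

A basic method of harmonic analysis is to transfer a multiplier problem to a
space in which it is easier to compute. Let $G$ be a unimodular group and
$\phi$ a bounded continuous function on $G$. The Fourier multiplier
$T_\phi\colon\lambda(f)\mapsto\lambda(\phi f)$ acts on the noncommutative
$L^p$-spaces of the group von Neumann algebra $\LL G$, whose norms are hard
to estimate. The Herz--Schur multiplier, which multiplies a kernel on
$G\times G$ by $\phi(s^{-1}t)$, acts on the much more accessible Schatten
classes $S_p(L^2(G))$. Bo\.zejko and Fendler \cite{BF84} showed that for
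$p=\infty$ these operators have the same completely bounded norm. For
$1<p<\infty$, Neuwirth and Ricard \cite{NR} (for discrete groups) and Caspers
and de la Salle \cite{CS} (in general) proved that
\begin{equation}\label{eq-transfer}
\Scb{\phi}\le\Fcb{\phi},
\quad\text{with equality if $G$ is amenable.}
\end{equation}

These papers leave open whether equality, or at least a reverse inequality
with a constant, holds for all groups. This is the Fourier--Schur
transference problem. Parcet, Ricard and de la Salle \cite{PRS} proved a local
reverse inequality, with a constant depending on the support of $\phi$. To our
knowledge no group was known for which the two norms differ. The problem
matters because the rigidity theorems of Lafforgue and de la Salle \cite{LS}
are proved for Schur multipliers, whereas the invariants of $\LL G$ which one
wants to compute are governed by Fourier multipliers (see \cite[\S2]{dlS}).
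For instance, the recent preprint \cite{SL3} obtains the Schur approximation
property for $\SL_3$ in the range $4/3\le p\le4$, but leaves open the
completely bounded approximation property of $L^p(\LL\SL_3(\Z))$.

Here we settle the transference problem in the negative. If $z\in\T$ and
$z\ne\pm1$, then the function
\[
\phi_z(s)=z^{|s|}
\]
on the free group $\F_2$ is a completely bounded Herz--Schur multiplier on
$S_p$ for \emph{every} $1<p<\infty$, while $T_{\phi_z}$ is unbounded on
$L^p(\LL\F_2)$ for \emph{every} $p\ne2$. Thus transference cannot be rescued by
allowing a constant, by moving the exponent towards $2$, or by asking only for
boundedness of the Fourier multiplier.

Our setting has a parallel in the work of Echterhoff and Quigg \cite{EQ} on induced
coactions. They replace a coaction by its Fell bundle of spectral subspaces,
and then pull this bundle back in two ways: to the groupoid $G\times G$, which
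gives the crossed product, and along a quotient map, which gives the induced
coaction. A function on $G$ multiplies the fibers of a bundle, and so it can
be pulled back too. We use the second operation in \S6, in an elementary case for which we
prove what is needed. The first turns a Fourier multiplier into a Herz--Schur
multiplier. Its advantage is that $G\times G$ has subgroupoids which do not
come from subgroups of $G$, and each of them yields a conditional expectation.
The second allows us to realize Herz--Schur multipliers as Fourier
multipliers of a larger group.

After the preliminaries in \S2, we apply in \S3 the martingale inequalities of
Pisier and Xu \cite{PX} to a chain of such subgroupoids. We find that, for
$1<p<\infty$, a radial function on a free group is a completely bounded
Herz--Schur multiplier exactly when the corresponding function on $\Z$ is one
(Theorem~\ref{thm-tree}). This is quite different from the case $p=\infty$,
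which was described by Haagerup, Steenstrup and Szwarc \cite{HSS}. In \S4 we
compute the order of growth of the Fourier norm of $\phi_{rz}$ as $r\to1$
(Theorem~\ref{thm-free}). The computation takes place in the radial
subalgebra, as does the proof by Bo\.zejko and Fendler \cite{BF06} that
spherical partial sums diverge for $p>3$. It follows that transference fails
for every discrete group containing $\F_2$, and hence that it characterizes
amenability among discrete linear groups. In \S5 we treat $\SL_2(\R)$ and the
groups $\SO_0(n,1)$.

In \S6 we turn to the theorem of de Leeuw \cite{dL} that a continuous
$L^p$-multiplier on $\R^n$ restricts to an $L^p$-multiplier on every subgroup.
Caspers, Parcet, Perrin and Ricard \cite{CPPR} extended it to nonabelian
groups under hypotheses such as the existence of small almost invariant
neighborhoods, and \cite{CJKM} gives a version with a constant depending on
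the support. We show that the theorem is false for general unimodular groups,
even for a cocompact lattice in a Lie group (Theorem~\ref{thm-deleeuw}).
Finally, in \S7 we allow multipliers of semidirect product bundles, and prove
that transference then characterizes amenability among all countable groups.
For scalar multipliers we do not decide the case of nonamenable groups
without free subgroups.

\section{Preliminaries and notation}

Groups are either discrete, or second countable, locally compact and
unimodular. Unless stated otherwise $1<p<\infty$, and $p'$ is the conjugate
exponent. We write $\tau$ for the Plancherel trace on $\LL G$, so that
$f\mapsto\lambda(f)$ identifies $L^2(G)$ with $L^2(\LL G)$.

\begin{defn}
For $\phi\in C_b(G)$ let $T_\phi$ be the operator
$\lambda(f)\mapsto\lambda(\phi f)$ on $L^2(\LL G)$. We denote by
$\Fn{\phi}\in[0,\infty]$ the least $C$ such that
$\|T_\phi x\|_p\le C\|x\|_p$ for $x\in L^2(\LL G)\cap L^p(\LL G)$. The
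supremum of the corresponding constants for $T_\phi\otimes\id$ on
$L^p(\LL G\otimes M_n)$, $n\ge1$, is denoted by $\Fcb{\phi}$.

If $m$ is a bounded measurable function on a product $X\times Y$ of measure
spaces, let $M_m$ be the operator which multiplies the kernel of a
Hilbert--Schmidt operator $L^2(Y)\to L^2(X)$ by $m$. We write $\Scb{m}$ for its
completely bounded norm on $S_p$, defined in the same way. For
$\phi\in C_b(G)$ we let $\Scb{\phi}$ be the norm of the symbol
$(s,t)\mapsto\phi(s^{-1}t)$.
\end{defn}

Each of these norms takes the same value at $p$ and $p'$. Indeed, the
Hilbert space adjoint of $T_\phi$ is $T_{\bar\phi}$, and complex conjugation
of functions is isometric for all the $p$-norms and intertwines $T_\phi$ with
$T_{\bar\phi}$. The same applies to $M_m$. We shall also use that, for a
continuous symbol $m$ on $X\times X$ and a Radon measure of full support,
$\Scb{m}$ is the supremum of the norms of the restrictions of $m$ to finite
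subsets \cite[Theorem 1.19]{LS}.

For a discrete group $G$ the terminology of \cite{EQ} applies as follows.
The group algebra consists of the finitely supported sections of the trivial
Fell bundle $\C\times G$. Its pull-back along the groupoid homomorphism
$(s,t)\mapsto s^{-1}t$ is the trivial bundle over the pair groupoid, whose
finitely supported sections are matrices. The Herz--Schur multiplier is
multiplication by the pull-back of $\phi$. We record how Schur multipliers
behave under further pull-backs and under restriction to subgroupoids.

\begin{lem}\label{lem-schur}
Let all index sets below be discrete.
\begin{enumerate}
\item If $m(x,y)=a(x)\,m'(f(x),g(y))\,b(y)$, where $f$ and $g$ are arbitrary
maps and $|a|,|b|\le1$, then $\Scb{m}\le\Scb{m'}$.
\item If $R$ is an equivalence relation on $X$, then $M_{1_R}$ is a
trace-preserving conditional expectation. If $m$ vanishes off $R$, then
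$\Scb{m}$ is the supremum of the norms of its restrictions to the classes
of $R$.
\end{enumerate}
\end{lem}

\begin{proof}
For (1), define isometries by $V\delta_x=\delta_{f(x)}\otimes\delta_x$ and
$W\delta_y=\delta_{g(y)}\otimes\delta_y$. Then
\[
M_m(A)=a\,V^*\bigl((M_{m'}\otimes\id)(VAW^*)\bigr)W\,b,
\]
and the same formula holds with matrix coefficients. In (2), $M_{1_R}$ is the
compression to the diagonal blocks given by the classes. We have
$M_m=M_mM_{1_R}$, and the $S_p$-norm of a block diagonal matrix is the
$\ell^p$-sum of the norms of its blocks.
\end{proof}

Two inequalities will be quoted. The first is the boundedness of triangular
truncation \cite{GK}: the symbol $1_{i\ge j}$ on $\Z\times\Z$ has finite
$M_{cb}(S_p)$-norm. The second is the noncommutative Burkholder--Gundy
inequality \cite{PX}, of which we need the following case. Let
$E_0,\dots,E_{D+1}$ be the trace-preserving conditional expectations onto a
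decreasing chain of unital $^*$-subalgebras of a matrix algebra. If
$2\le p<\infty$ and $y_k$ lies in the range of $E_k-E_{k+1}$ for
$0\le k\le D$, then
\begin{equation}\label{eq-BG}
\kappa_p^{-1}\Bigl\|\sum_ky_k\Bigr\|_p
\le\max\Bigl\{\Bigl\|\Bigl(\sum_ky_ky_k^*\Bigr)^{1/2}\Bigr\|_p,
\Bigl\|\Bigl(\sum_ky_k^*y_k\Bigr)^{1/2}\Bigr\|_p\Bigr\}
\le\kappa_p\Bigl\|\sum_ky_k\Bigr\|_p,
\end{equation}
where $\kappa_p$ depends only on $p$. The two terms in the maximum are the
$S_p$-norms of the row matrix and of the column matrix with entries $y_k$.

\section{Radial multipliers and subgroupoids}

In this section we show that, as far as radial Schur multipliers on $S_p$ are
concerned, every tree behaves like a line. We identify a tree with its set of
vertices and write $d$ for the path metric.

\begin{thm}\label{thm-tree}
For every $1<p<\infty$ there is a constant $C_p$ with the following property.
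If $X$ is a tree and $\psi\colon\{0,1,2,\dots\}\to\C$ is bounded, then
\[
\Scb{\psi\circ d}\le C_p\Scb{\psi_\Z},
\]
where $\psi_\Z(i,j)=\psi(|i-j|)$ for $i,j\in\Z$. If $X$ contains a
bi-infinite geodesic, then also $\Scb{\psi_\Z}\le\Scb{\psi\circ d}$.
\end{thm}

\begin{proof}
The last assertion follows by restricting to the geodesic. For the first we
may assume that $p\ge2$, that $X$ is finite, and that $A=\Scb{\psi_\Z}$ is
finite. Choose a root $o$, put $|s|=d(o,s)$, and let $D=\max_s|s|$. Let
$(s|t)$ be the length of the common part of the geodesics from $o$ to $s$ and
from $o$ to $t$, so that
\[
d(s,t)=|s|+|t|-2(s|t).
\]
For $0\le k\le D+1$ put
\[
R_k=\{(s,t)\in X\times X: s=t\text{ or }(s|t)\ge k\}.
\]
These equivalence relations decrease from $R_0=X\times X$ to the diagonal
$R_{D+1}$. Let $E_k=M_{1_{R_k}}\otimes\id$ be the corresponding conditional
expectations on $B(\ell^2X)\otimes M_n$.

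Let $x\in B(\ell^2X)\otimes M_n$ and $y=(M_{\psi\circ d}\otimes\id)x$. For
$0\le k\le D$ set
\[
x_k=(E_k-E_{k+1})x,\qquad y_k=(E_k-E_{k+1})y.
\]
Both matrices are supported on the pairs $s\ne t$ with $(s|t)=k$. On these
pairs $d(s,t)=|s|+|t|-2k$, and therefore
\begin{equation}\label{eq-level}
y_k(s,t)=\psi\bigl(\bigl|\,|s|+|t|-2k\,\bigr|\bigr)\,x_k(s,t)
\qquad\text{for all }s,t\in X.
\end{equation}

Consider the row matrix $[x_0\ \cdots\ x_D]$. Its rows are indexed by $s$ and
its columns by pairs $(t,k)$. By \eqref{eq-level}, the row matrix
$[y_0\ \cdots\ y_D]$ is obtained from it by the Schur multiplier with symbol
\[
\bigl(s,(t,k)\bigr)\mapsto\psi_\Z\bigl(|s|,\,2k-|t|\bigr).
\]
This is a pull-back of $\psi_\Z$, so Lemma~\ref{lem-schur} gives
\[
\Bigl\|\Bigl(\sum_ky_ky_k^*\Bigr)^{1/2}\Bigr\|_p
\le A\,\Bigl\|\Bigl(\sum_kx_kx_k^*\Bigr)^{1/2}\Bigr\|_p .
\]
For the column matrices the symbol is
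$((s,k),t)\mapsto\psi_\Z(|s|-2k,-|t|)$, and we obtain the same inequality for
the other square function. Two applications of \eqref{eq-BG} now yield
\[
\Bigl\|\sum_ky_k\Bigr\|_p\le\kappa_p^2A\,\Bigl\|\sum_kx_k\Bigr\|_p
=\kappa_p^2A\,\|x-E_{D+1}x\|_p\le2\kappa_p^2A\,\|x\|_p .
\]
Finally $y=\psi(0)E_{D+1}x+\sum_ky_k$ and $|\psi(0)|\le A$. Thus we may take
$C_p=1+2\kappa_p^2$.
\end{proof}

Let $\F$ be a nontrivial free group with word length $|\cdot|$. Then
$|s^{-1}t|$ is the distance in its Cayley tree. For $|w|\le1$ we put
$\phi_w(s)=w^{|s|}$, and we let $\chi_n$ be the characteristic function of the
ball of radius $n$.

\begin{cor}\label{cor-radial}
A radial function $s\mapsto\psi(|s|)$ on $\F$ is a completely bounded
Herz--Schur multiplier on $S_p$ if and only if $n\mapsto\psi(|n|)$ is a
completely bounded Fourier multiplier on $L^p(\T)$. In particular, for every
$1<p<\infty$,
\[
\sup_{|w|\le1}\Scb{\phi_w}<\infty
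\qquad\text{and}\qquad
\sup_{n\ge0}\Scb{\chi_n}<\infty .
\]
\end{cor}

\begin{proof}
The first statement is Theorem~\ref{thm-tree} combined with
\eqref{eq-transfer} for the group $\Z$. For the bounds it is enough to
consider the symbols on $\Z\times\Z$. Write $w=rz$ with $0\le r\le1$ and
$z\in\T$. The symbol $r^{|i-j|}$ is an average of the symbols
$\zeta^i\bar\zeta^j$, $\zeta\in\T$, so it has norm at most $1$. Moreover
\[
z^{|i-j|}=z^i\bar z^j1_{i\ge j}+\bar z^iz^j1_{j\ge i+1},
\qquad
1_{|i-j|\le n}=1_{i+n\ge j}-1_{i-n-1\ge j}.
\]
By Lemma~\ref{lem-schur}, each of the four terms on the right has norm at
most that of triangular truncation.
\end{proof}

\section{Failure of transference for free groups}

The relations $R_k$ depend on the root and are not translation invariant, so
the preceding proof says nothing about $\LL\F$. We now show that its
conclusion is false there. The multiplier $\phi_z$ rotates the spectral
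parameter of a radial function. It can therefore move a singularity from the
interior of the spectrum to its edge, where the singularity has a larger
$L^p$-norm.

\begin{thm}\label{thm-free}
Let $\F$ be a free group of finite rank at least $2$, let
$z\in\T\setminus\{\pm1\}$, and let $1<p<\infty$.
\begin{enumerate}
\item There are constants $c,C>0$ such that, for $1/2\le r<1$,
\[
c\,(1-r)^{-|1-2/p|}\le\Fn{\phi_{rz}}\le\Fcb{\phi_{rz}}
\le C\,(1-r)^{-|1-2/p|}.
\]
\item $\Scb{\phi_z}<\infty$, but $\Fn{\phi_z}=\infty$ if $p\ne2$.
\end{enumerate}
\end{thm}

\begin{proof}
By duality we may assume that $p\ge2$. Constants may depend on $\F$, $z$ and
$p$, and may change from line to line.

The upper bound in (1) follows from a known factorization (see \cite{HSS}).
Fix an end of the Cayley tree, and let $s_0=s,s_1,s_2,\dots$ be the ray from
$s$ to this end. For $|w|<1$ we have
\[
w^{d(s,t)}=(1-w^2)\sum_{k,l\ge0}w^{k+l}\,1_{s_k=t_l}.
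\]
The vectors $\sum_kw^k\delta_{s_k}$ have norm $(1-|w|^2)^{-1/2}$. Hence the
Herz--Schur multiplier of $\phi_w$ has completely bounded norm at most
$|1-w^2|/(1-|w|^2)\le2/(1-|w|)$ on $B(\ell^2\F)$. By \cite{BF84} the same
bound holds for $T_{\phi_w}$ on $\LL\F$. Since $T_{\phi_w}$ is a contraction on
$L^2$, interpolation gives the upper bound.

For the lower bounds let $b+1$ be the degree of the Cayley tree, so that
$b\ge3$, and put $A=\sum_{|s|=1}\lambda(s)$. By Kesten's theorem
\cite{Kes,FTP}, the distribution of $A$ with respect to $\tau$ is the image
under $\theta\mapsto2\sqrt b\cos\theta$ of the measure
\[
\frac{2b(b+1)}{\pi}\,\frac{\sin^2\theta}{(b+1)^2-4b\cos^2\theta}\,d\theta
\qquad\text{on }[0,\pi].
\]
This measure is bounded above and below by positive multiples of
$\sin^2\theta\,d\theta$.

For $|\zeta|<1$ put $u=\zeta/\sqrt b$ and $h_\zeta(s)=u^{|s|}$. Then
$h_\zeta\in\ell^2\F$. A vertex $s\ne e$ has one neighbor of length $|s|-1$ and
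$b$ neighbors of length $|s|+1$, from which we get
\[
(1-uA+bu^2)\,h_\zeta=(1-u^2)\,\delta_e .
\]
At the point $2\sqrt b\cos\theta$ of the spectrum of $A$, the operator
$1-uA+bu^2$ takes the nonzero value
$(1-\zeta e^{i\theta})(1-\zeta e^{-i\theta})$. Thus
$\lambda(h_\zeta)=(1-u^2)(1-uA+bu^2)^{-1}$ belongs to $\LL\F$. Since
$2/3\le|1-u^2|\le4/3$, we have
\begin{equation}\label{eq-resolvent}
\|\lambda(h_\zeta)\|_p^p\asymp
\int_0^\pi\frac{\sin^2\theta\,d\theta}
{|1-\zeta e^{i\theta}|^p\,|1-\zeta e^{-i\theta}|^p},
\end{equation}
with constants independent of $\zeta$.

Suppose first that $\zeta=r\bar z$ with $1/2\le r<1$. Because $z\ne\bar z$, for
each $\theta$ one of the two factors in the denominator is bounded below by a
positive constant. Also $|1-re^{i\alpha}|\ge c\,(1-r+|\alpha|)$ for
$|\alpha|\le\pi$. Therefore
\begin{equation}\label{eq-bulk}
\|\lambda(h_{r\bar z})\|_p^p
\le C\int_{-\pi}^{\pi}\frac{d\alpha}{(1-r+|\alpha|)^p}\le C\,(1-r)^{1-p}.
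\end{equation}
Suppose next that $\zeta=\varrho\in[1/4,1)$. For $0\le\theta\le1-\varrho$ we
have $|1-\varrho e^{\pm i\theta}|\le2(1-\varrho)$ and $\sin\theta\ge\theta/2$.
Integrating over this interval only, we get
\begin{equation}\label{eq-edge}
\|\lambda(h_\varrho)\|_p^p\ge c\,(1-\varrho)^{3-2p}.
\end{equation}

Now $\phi_wh_\zeta=h_{w\zeta}$. Taking $w=rz$ and $\zeta=r\bar z$, and comparing
\eqref{eq-bulk} with \eqref{eq-edge} for $\varrho=r^2$, we obtain
$\Fn{\phi_{rz}}^p\ge c\,(1-r)^{2-p}$. This completes the proof of (1). Taking
$w=z$ instead gives $\Fn{\phi_z}^p\ge c\,(1-r)^{2-p}$ for all $r\in[1/2,1)$,
so that $\Fn{\phi_z}=\infty$ if $p>2$. The Herz--Schur bound in (2) is
contained in Corollary~\ref{cor-radial}.
\end{proof}

\begin{cor}\label{cor-subgroup}
Let $G$ be a discrete group containing $\F_2$. There is a function $\phi$ on
$G$ such that $\Scb{\phi}<\infty$ for all $1<p<\infty$ and $\Fn{\phi}=\infty$
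for all $p\ne2$. There are also finitely supported functions $\psi_n$ on $G$
such that
\[
\sup_n\Scb{\psi_n}<\infty\quad\text{for all }1<p<\infty,
\qquad
\Fn{\psi_n}\to\infty\quad\text{for all }p\ne2.
\]
\end{cor}

\begin{proof}
Extend $\phi_i$ by zero from $\F_2$ to a function $\phi$ on $G$. The symbol
$\phi(s^{-1}t)$ vanishes unless $s$ and $t$ lie in the same left coset of
$\F_2$, and on each coset it is a copy of the symbol of $\phi_i$. By
Lemma~\ref{lem-schur} the Herz--Schur norm is unchanged. The space
$L^p(\LL\F_2)$ is an isometric subspace of $L^p(\LL G)$ on which $T_\phi$ acts
as $T_{\phi_i}$, so $\Fn{\phi}=\infty$ for $p\ne2$.

Let $\psi_n$ be the extension by zero of $\chi_n\phi_i$. Its Herz--Schur norm
is bounded in $n$ by Corollary~\ref{cor-radial}. For $x$ in the group algebra
we have $T_{\psi_n}x=T_\phi x$ for large $n$. Since the group algebra is dense
in $L^p(\LL G)$, no subsequence of $\Fn{\psi_n}$ can be bounded when $p\ne2$.
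\end{proof}

\begin{cor}
Let $G$ be a discrete group which is linear over a field, and let
$p\in(1,\infty)$, $p\ne2$. Then $G$ is amenable if and only if every completely
bounded Herz--Schur multiplier on $S_p(\ell^2G)$ is a bounded Fourier
multiplier on $L^p(\LL G)$.
\end{cor}

\begin{proof}
One direction is \eqref{eq-transfer}. If $G$ is not amenable, it has a finitely
generated subgroup which is not amenable. This subgroup contains $\F_2$ by the
Tits alternative \cite{Tits}, and Corollary~\ref{cor-subgroup} applies.
\end{proof}

\begin{rem}
For $p>3$ the functions $\chi_n$ already separate the two norms. They are
uniformly bounded as Herz--Schur multipliers by Corollary~\ref{cor-radial},
but not as Fourier multipliers by \cite{BF06}.
\end{rem}

\section{The Lorentz groups}

The same phenomenon occurs for connected groups. Let $n\ge2$, and let $G$ be a
connected Lie group with finite center which is locally isomorphic to
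$\SO_0(n,1)$. Then $G$ acts transitively on real hyperbolic space
$\HH^n=\{(x,y):x\in\R^{n-1},\ y>0\}$, and the stabilizer $K$ of $o=(0,1)$ is
compact. For $\beta\in\R$ we put
\[
\omega_\beta(g)=\bigl(\cosh d(o,go)\bigr)^{i\beta}.
\]
For $G=\SL_2(\R)$ this is $\bigl(\tr(g^*g)/2\bigr)^{i\beta}$.

\begin{thm}\label{thm-lorentz}
Let $\beta\ne0$. Then $\Scb{\omega_\beta}<\infty$ for all $1<p<\infty$, and
$\Fn{\omega_\beta}=\infty$ for all $p\ne2$.
\end{thm}

\begin{proof}
We have $\omega_\beta(g^{-1}h)=(\cosh d(go,ho))^{i\beta}$ and
\begin{equation}\label{eq-cosh}
\cosh d\bigl((x,y),(x',y')\bigr)=\frac{|x-x'|^2+y^2+y'^2}{2yy'}
=\frac{|(x,y,0)-(x',0,y')|^2}{2yy'}.
\end{equation}
Thus, up to unimodular functions of $g$ and of $h$, the Herz--Schur symbol is a
pull-back of the symbol $m(\xi,\eta)=|\xi-\eta|^{2i\beta}$ on
$\R^{n+1}\times\R^{n+1}$. Off the diagonal, the derivatives of $m$ of order $k$
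are $O(|\xi-\eta|^{-k})$ for every $k$. Hence $\Scb{m}<\infty$ by the
H\"ormander--Mikhlin theorem for Schur multipliers \cite[Theorem A]{CGPT}.

Let $F\subset G$ be finite. The two maps in \eqref{eq-cosh} send $Fo$ to
disjoint finite subsets $F_1,F_2$ of $\R^{n+1}$. Choose continuous functions
$a_1,a_2\colon\R^{n+1}\to[0,1]$ with disjoint compact supports such that
$a_j=1$ on $F_j$. The symbol $a_1(\xi)m(\xi,\eta)a_2(\eta)$ is continuous and
has norm at most $\Scb{m}$, so the same bound holds for its restriction to
$F_1\times F_2$. By Lemma~\ref{lem-schur}, the Herz--Schur symbol of
$\omega_\beta$ has norm at most $\Scb{m}$ on $F\times F$. Since it is
continuous and $F$ is arbitrary, $\Scb{\omega_\beta}\le\Scb{m}$.

For the Fourier multiplier we may assume that $p>2$. Put $\rho=(n-1)/2$.
We view $K$-bi-invariant functions as functions on $\HH^n$, and normalize Haar
measure so that it maps to $y^{-n}\,dx\,dy$. The spherical transform is
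\[
\widehat f(\xi)=\int_{\HH^n}f(x,y)\,y^{\rho+i\xi}\,\frac{dx\,dy}{y^n}.
\]
By the spherical Plancherel theorem \cite[Chapter IV]{Hel}, it identifies the
$K$-bi-invariant corner of $(\LL G,\tau)$ with $L^\infty((0,\infty),\nu)$,
where
\[
d\nu(\xi)=c_n\,\bigl|\Gamma(\rho+i\xi)/\Gamma(i\xi)\bigr|^2\,d\xi .
\]
In particular $\|\lambda(f)\|_p=\|\widehat f\|_{L^p(\nu)}$. The density of $\nu$
is comparable to $\xi^2$ on $(0,1]$ and has polynomial growth.

For $\operatorname{Re}s>\rho$ the function $f_s(g)=(\cosh d(o,go))^{-s}$ lies in
$L^2(G)$. Using \eqref{eq-cosh} and integrating first in $x$, we find
\begin{align*}
\widehat{f_s}(\xi)
&=2^s\pi^\rho\,\frac{\Gamma(s-\rho)}{\Gamma(s)}
\int_0^\infty y^{s-\rho+i\xi-1}(1+y^2)^{\rho-s}\,dy\\
&=\frac{2^{s-1}\pi^\rho}{\Gamma(s)}\,
\Gamma\Bigl(\frac{s-\rho+i\xi}2\Bigr)\Gamma\Bigl(\frac{s-\rho-i\xi}2\Bigr),
\end{align*}
all integrals being absolutely convergent. By Stirling's formula,
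$|\Gamma(w)|\le Ce^{-|\operatorname{Im}w|}/|w|$ for
$0<\operatorname{Re}w\le1/2$. As $\beta\ne0$, it follows that for $0<\eps\le1$
and $\xi\ge0$
\[
\bigl|\widehat{f}_{\rho+\eps+i\beta}(\xi)\bigr|
\le\frac{Ce^{-\xi}}{\eps+\bigl|\xi-|\beta|\bigr|},
\qquad\text{whence}\qquad
\|\lambda(f_{\rho+\eps+i\beta})\|_p^p\le C\eps^{1-p}.
\]
On the other hand, the pole of $\Gamma$ at $0$ gives
$\widehat f_{\rho+\eps}(\xi)\ge c\,\eps^{-2}$ for $0\le\xi\le\eps$, and so
$\|\lambda(f_{\rho+\eps})\|_p^p\ge c\,\eps^{3-2p}$. Since
$\omega_\beta f_{\rho+\eps+i\beta}=f_{\rho+\eps}$, we conclude that
$\Fn{\omega_\beta}^p\ge c\,\eps^{2-p}$. Now let $\eps\to0$.
\end{proof}

\section{Pull-backs along quotient maps and de Leeuw's theorem}

We now use the second construction of \cite{EQ}, the pull-back along a quotient
map $q\colon G\to G/N$. Suppose that $G=N\rtimes Q$ with $N$ abelian. Then
$\LL G$ is graded over $Q$ with unit fiber $L^\infty(\widehat N)$, and
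$T_{\phi\circ q}$ multiplies the fiber over $s$ by $\phi(s)$. If $Q$ acts freely
and properly on a conull open subset of $\widehat N$, this bundle becomes a
family of bundles over the pair groupoid $Q\times Q$. The two kinds of
pull-back therefore agree. A related transference result for amenable actions
is due to Gonz\'alez-P\'erez \cite{GP}; in our situation there is a direct
proof.

\begin{prop}\label{prop-pullback}
Let $Q$ be a closed unimodular subgroup of $\SL_n(\R)$, acting on the additive
group $M_n(\R)$ by left multiplication. Let $G=M_n(\R)\rtimes Q$, and let
$q\colon G\to Q$ be the quotient map. Then $G$ is unimodular, and
\[
\Fcb{\phi\circ q}=\Scb{\phi}
\qquad\text{for all }\phi\in C_b(Q),\ 1<p<\infty .
\]
\end{prop}

\begin{proof}
The product in $G$ is $(a,s)(b,t)=(a+sb,st)$. Left and right multiplication by
$Q$ preserve Lebesgue measure on $M_n(\R)$. In particular $da\,ds$ is a left
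and right Haar measure on $G$. For $f\in C_c(G)$ and $\xi\in M_n(\R)$ put
\[
\widetilde f(\xi,s)=\int_{M_n(\R)}f(a,s)\,e^{-2\pi i\tr(\xi a)}\,da,
\qquad
k_f^\xi(s,t)=\widetilde f(\xi s,s^{-1}t).
\]
The definitions of convolution and involution give
\[
\widetilde{f*g}(\xi,s)=\int_Q\widetilde f(\xi,t)\,\widetilde g(\xi t,t^{-1}s)\,dt,
\qquad
\widetilde{f^*}(\xi,s)=\overline{\widetilde f(\xi s,s^{-1})}.
\]
Equivalently,
\begin{equation}\label{eq-kernels}
k_{f*g}^\xi(s,u)=\int_Qk_f^\xi(s,t)\,k_g^\xi(t,u)\,dt,
\qquad
k_{f^*}^\xi(s,t)=\overline{k_f^\xi(t,s)} .
\end{equation}

The set $\GL_n(\R)$ is conull in $M_n(\R)$. Let $D\subset\GL_n(\R)$ be a Borel
transversal for the cosets $\xi Q$. Since Lebesgue measure is right
$Q$-invariant, there is a nonzero $\sigma$-finite measure $\mu$ on $D$ such that
the bijection $(\xi,s)\mapsto\xi s$ from $D\times Q$ to $\GL_n(\R)$ carries
$d\mu(\xi)\,ds$ to Lebesgue measure. By the Plancherel theorem for $M_n(\R)$ and
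this change of variables, $f\mapsto(k_f^\xi)_{\xi\in D}$ extends to a unitary
\[
U\colon L^2(G)\to L^2\bigl(D,\mu;S_2(L^2(Q))\bigr).
\]
Let $\M=L^\infty(D,\mu)\mathbin{\bar\otimes}B(L^2(Q))$, with its usual trace, so
that the range of $U$ is $L^2(\M)$. By \eqref{eq-kernels}, $U$ carries left
convolutions to left multiplications by elements of $\M$, and right
convolutions to right multiplications. Taking commutants, we see that $U$
implements an isomorphism of $\LL G$ onto $\M$. It sends $\lambda(f)$ to $k_f$
and preserves $L^2$-norms, so it preserves the traces.

Finally,
\[
k^\xi_{(\phi\circ q)f}(s,t)=\phi(s^{-1}t)\,k_f^\xi(s,t).
\]
Hence $T_{\phi\circ q}$ corresponds to the operator on $L^p(D,\mu;S_p)$ which
applies the Herz--Schur multiplier of $\phi$ at each point of $D$. The
completely bounded norm of this operator is $\Scb{\phi}$.
\end{proof}

\begin{thm}\label{thm-deleeuw}
\leavevmode
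\begin{enumerate}
\item There are a unimodular Lie group $G$, a cocompact lattice
$\Lambda\subset G$, and a smooth function $\Phi\colon G\to\T$ such that
$T_\Phi$ is completely bounded on $L^p(\LL G)$ for all $1<p<\infty$, while
$T_{\Phi|_\Lambda}$ is unbounded on $L^p(\LL\Lambda)$ for all $p\ne2$.
\item On the connected group $G=M_2(\R)\rtimes\SL_2(\R)$ there is a real
analytic function $\Phi\colon G\to\T$ such that $T_\Phi$ is completely bounded
on $L^p(\LL G)$ for all $1<p<\infty$, while the restriction of $\Phi$ to the
closed subgroup $\SL_2(\R)$ is an unbounded Fourier multiplier for all
$p\ne2$.
\end{enumerate}
\end{thm}

\begin{proof}
For (1), let $Q\cong\F_2$ be the subgroup of $\SL_2(\Z)$ generated by
$\left(\begin{smallmatrix}1&2\\0&1\end{smallmatrix}\right)$ and
$\left(\begin{smallmatrix}1&0\\2&1\end{smallmatrix}\right)$. Put
\[
G=M_2(\R)\rtimes Q,\qquad\Lambda=M_2(\Z)\rtimes Q,\qquad\Phi=\phi_i\circ q .
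\]
Then $\Lambda$ is a cocompact lattice and $\Phi$ is locally constant. By
Proposition~\ref{prop-pullback} and Corollary~\ref{cor-radial}, $T_\Phi$ is
completely bounded on $L^p(\LL G)$. But $Q$ is a subgroup of the discrete group
$\Lambda$, and $T_{\Phi|_\Lambda}$ acts on the subspace $L^p(\LL Q)$ as
$T_{\phi_i}$. It is therefore unbounded for $p\ne2$ by Theorem~\ref{thm-free}.

For (2), take $Q=\SL_2(\R)$ and $\Phi=\omega_1\circ q$, and combine
Proposition~\ref{prop-pullback} with Theorem~\ref{thm-lorentz}.
\end{proof}

\begin{rem}
The example in (1) also shows that de Leeuw's compactification theorem, which
compares a multiplier on $G$ with the same multiplier on $G$ made discrete, does
not extend to all unimodular groups. Indeed, the discretized group still
contains $Q$. Both examples show that a completely bounded Fourier multiplier
which is constant on the cosets of an abelian normal subgroup need not descend
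to a bounded multiplier of the quotient. They do not decide whether
multipliers of $\SL_n(\R)$ restrict to $\SL_n(\Z)$.
\end{rem}

\section{Amenability and transference for bundles}

Corollary~\ref{cor-subgroup} requires a free subgroup. This hypothesis can be
removed if the trivial bundle is replaced by a semidirect product bundle. Let
a countable group $G$ act on a standard probability space $(X,\mu)$, preserving
the measure. The von Neumann algebra $\M=L^\infty(X)\rtimes G$ is generated by
the Fell bundle with fibers $L^\infty(X)u_g$, where
$u_gfu_g^*=f(g^{-1}\,\cdot\,)$. We denote its canonical trace by $\tau$.

\begin{defn}
For a bounded measurable function $\Phi$ on $G\times X$, let $T_\Phi$ be the
operator on $L^2(\M)$ given by $T_\Phi(fu_g)=\Phi(g,\cdot)fu_g$. Its pull-back
to the pair groupoid is the family of symbols
\[
m_x(s,t)=\Phi(s^{-1}t,\,s^{-1}x),\qquad x\in X,
\]
and we put $\Scb{\Phi}=\esssup_x\Scb{m_x}$.
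\end{defn}

When $X$ is a point we recover the definitions of \S2.

\begin{thm}\label{thm-amenable}
Let $G$ be a countable group and let $p\in(1,\infty)$, $p\ne2$. The following
are equivalent:
\begin{enumerate}
\item $G$ is amenable;
\item for every probability measure preserving action of $G$ and every $\Phi$,
the completely bounded norm of $T_\Phi$ on $L^p(\M)$ is at most $\Scb{\Phi}$;
\item for the Bernoulli action of $G$ on $[0,1]^G$, the operator $T_\Phi$ is
bounded on $L^p(\M)$ whenever $\Scb{\Phi}<\infty$.
\end{enumerate}
\end{thm}

\begin{proof}
For (1)$\Rightarrow$(2) we follow the F\o lner argument of \cite{NR}. The
regular representation
$\pi\colon\M\to L^\infty(X)\mathbin{\bar\otimes}B(\ell^2G)$ sends $fu_g$ to the
field of matrices whose $(s,sg)$ entry at $x$ is $f(s^{-1}x)$, the other entries
being zero. Let $(F_k)$ be a right F\o lner sequence, and let $\iota_k(a)$ be the
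compression of $\pi(a)$ to $\ell^2F_k$. Give
$L^\infty(X)\otimes B(\ell^2F_k)$ its normalized trace $\tau_k$. The map
$\iota_k$ is unital, completely positive and trace preserving, and hence
completely contractive for every $L^p$-norm.

If $a=fu_g$ and $b=f'u_h$, then
\[
\tau_k\bigl(\iota_k(a)\iota_k(b)\bigr)
=\frac{|F_k\cap F_kg^{-1}|}{|F_k|}\,\tau(ab)\to\tau(ab),
\]
and $\iota_k(T_\Phi a)(x)=M_{m_x}\bigl(\iota_k(a)(x)\bigr)$. For finite sums $a$
and $b$ of such elements, H\"older's inequality therefore gives
\[
|\tau(T_\Phi(a)b)|
=\lim_k\bigl|\tau_k\bigl(\iota_k(T_\Phi a)\iota_k(b)\bigr)\bigr|
\le\Scb{\Phi}\,\|a\|_p\|b\|_{p'} .
\]
The same computation works with matrix coefficients, and (2) follows by
density. It is clear that (2) implies (3).

Suppose now that $G$ is not amenable, and let $X=[0,1]^G$. The Bernoulli action
is essentially free. By the theorem of Gaboriau and Lyons \cite{GL}, there is
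an essentially free measure preserving action $(w,x)\mapsto w\cdot x$ of
$\F_2$ on $X$ whose orbits are almost everywhere contained in $G$-orbits. After
discarding a null set we may define
\[
\Phi(g,x)=
\begin{cases}
i^{|w|}&\text{if }g^{-1}x=w^{-1}\cdot x\text{ for some }w\in\F_2,\\
0&\text{otherwise.}
\end{cases}
\]
Identify $G$ with the orbit of $x$ by $s\mapsto s^{-1}x$. Then $m_x$ vanishes
on pairs of points in different $\F_2$-orbits. If the $\F_2$-orbit of $y$ is
parametrized by $v\mapsto v^{-1}\cdot y$, the restriction of $m_x$ to this orbit
is $(v,v')\mapsto\phi_i(v^{-1}v')$. Lemma~\ref{lem-schur} and
Corollary~\ref{cor-radial} show that $\Scb{\Phi}=\Scb{\phi_i}<\infty$.

On the other hand, put $X_{w,g}=\{x:g^{-1}x=w^{-1}\cdot x\}$ and
\[
v_w=\sum_{g\in G}1_{X_{w,g}}u_g\in\M,\qquad w\in\F_2 .
\]
These are the unitaries associated with the elements $w$ of the full group of
the action. They form a representation of $\F_2$, and $\tau(v_w)=0$ for $w\ne e$
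by freeness. Thus $\lambda(w)\mapsto v_w$ extends to an isometric embedding of
$L^p(\LL\F_2)$ in $L^p(\M)$. Since $T_\Phi v_w=i^{|w|}v_w$,
Theorem~\ref{thm-free} shows that $T_\Phi$ is unbounded on $L^p(\M)$. Hence (3)
fails.
\end{proof}

\begin{rem}
The function $\Phi$ in the last proof depends on $x$. Averaging over $X$
preserves the Schur bound, but we see no reason for it to preserve the
unboundedness of $T_\Phi$. It thus remains open whether there is a nonamenable
discrete group, necessarily without nonabelian free subgroups, for which
transference holds for all scalar multipliers.
\end{rem}

\end{document}
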